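\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ls}{\lesssim}

\begin{document}
\title{On the Null--Spacelike Junction\\ in the Collapse of Charged Scalar Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study analytically the interior of a spherical black hole with a charged, massless scalar field, assuming that the field on the event horizon has the oscillating tail predicted by Hod and Piran. For every non-zero coupling we prove mass inflation along the whole Cauchy horizon, at the rate set by the inner surface gravity. Where this horizon contracts to zero radius we determine the adjoining spacelike singularity. Its Kasner exponents do not tend to the values $(1,0,0)$ found for non-oscillating fields. They are governed by a complex parameter that runs forever around a circle, whose radius depends only on the mass, the charge and the coupling.
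\end{abstract}

\section{Introduction}

The exterior of a spherical charged black hole is expected to settle down to the Reissner--Nordstr\"om metric. The interior behaves differently. The decaying radiation that enters the hole is infinitely blueshifted at the Cauchy horizon \cite{Penrose}, and this should make the mass function diverge there \cite{PI,Ori}. The inner structure therefore depends on the form of the late-time tail.

Simulations of the collapse of a charged scalar field by Hod and Piran \cite{HPmass} and by Oren and Piran \cite{OP} show a weak null singularity that contracts to $r=0$ and is then replaced by a spacelike one. Oren and Piran measured $r_v\sim v^{-2}$ near the Cauchy horizon, and a growth rate of the mass within $10$--$20\%$ of the inner surface gravity. On the event horizon they confirmed the tail predicted in \cite{HPtail},
\begin{equation}\label{tail}
\phi\sim e^{iqv/r_+}\,v^{-1-\sqrt{1-4q^2}},\qquad q=eQ_\infty ,
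\end{equation}
where $e$ is the coupling, $Q_\infty$ is the final charge and $r_\pm$ are the horizon radii. Gajic \cite{Gajic} has proved a precise version of this law for the linear equation, for small $|q|$ or near extremality. It contains an extra factor $(\log v)^{-2}$ when $|q|=\frac12$, and a factor periodic in $\log v$ when $|q|>\frac12$.

Previous rigorous work covers several parts of this picture. For a neutral field the weak null singularity and mass inflation were established in \cite{Daf,LO,LOS,Gautam}. For a charged field Van de Moortel proved, from bounds on the event horizon, that a singular Cauchy horizon forms \cite{V18} and that it cannot close off the space-time \cite{V23}. He obtained mass inflation up to an alternative in which part of the Cauchy horizon is static \cite{V21}. Continuity of the metric there was proved in \cite{V18,KV}.

The closest work is Van de Moortel's analysis of the junction between the two singularities \cite{V25a,V25b}. He assumes that on an outgoing ray inside the hole
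\begin{equation}\label{vdm}
|D_v\phi|\asymp v^{-s},\qquad |\im(\bar\phi D_v\phi)|\ll v^{-s},\qquad |D_v^2\phi|\ls v^{-s-1},\qquad s>1 .
\end{equation}
He then proves that the singularity is spacelike near the junction, with Kasner exponents tending to $(1,0,0)$, and conjectures that this degeneration is generic. The case $s=1$, which corresponds to $|q|\ge\frac12$, is left open there. Moreover, we shall see that the tail (\ref{tail}) violates (\ref{vdm}) for \emph{every} $q\neq0$, because it still oscillates at the Cauchy horizon, with frequency $q/r_-$.

In this work we follow the tail (\ref{tail}), in the fully nonlinear theory, from the event horizon to $r=0$. We exclude the static alternative and find the exact rate of mass inflation. Our main result concerns the coefficient $\Psi(v)$ in $\phi\approx\Psi\log r$, which fixes the Kasner exponents. Towards the junction it follows the circle
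\begin{equation}\label{circle}
\Xi(v)=\Psi_0+R\,e^{i\vartheta(v)},\qquad \vartheta'(v)\to\frac q{r_-},\qquad R^2=\frac{r_+-r_-}{\pi|q|\,r_-},
\end{equation}
except that the electric field inverts any part of the circle that lies in the unit disc. The radius is independent of the amplitude and of the decay rate of the tail. The tail itself is a hypothesis throughout; we do not derive it from the exterior evolution.

Section 2 gives the equations and the data. Section 3 divides the interior into regions and estimates the solution in them. Section 4 contains the theorems on the Cauchy horizon and on the spacelike singularity.

\section{Formulation of the problem}

\subsection{The equations}

We use the line element $-\Omega^2du\,dv+r^2d\sigma^2$, with $d\sigma^2$ the unit sphere, and the potential $A\,dv$. Thus $D_u=\partial_u$ and $D_v=\partial_v+ieA$, and the remaining gauge transformations depend only on $v$. Subscripts $u,v$ on functions denote derivatives. Put
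\[
\rho=r^2,\qquad \zeta=rD_u\phi,\qquad\theta=rD_v\phi .
\]
The Einstein--Maxwell--scalar equations \cite{OP,Kom} are
\begin{align}
&\rho_{uv}=-\tfrac12\Omega^2(1-Q^2/\rho),\label{e1}\\
&\rho\,(\log\Omega^2)_{uv}=-2\re(\zeta\bar\theta)+\tfrac12\Omega^2+2r_ur_v-\Omega^2Q^2/\rho,\label{e2}\\
&(r_u/\Omega^2)_u=-\frac{|\zeta|^2}{r\Omega^2},\qquad (r_v/\Omega^2)_v=-\frac{|\theta|^2}{r\Omega^2},\label{ray}\\
&D_u\theta=-\frac{r_v\zeta}r+\frac{ieQ\Omega^2\phi}{4r},\qquad
D_v\zeta=-\frac{r_u\theta}r-\frac{ieQ\Omega^2\phi}{4r},\label{wave}\\
&Q_u=-er\im(\phi\bar\zeta),\qquad Q_v=er\im(\phi\bar\theta),\qquad \partial_uA=\frac{Q\Omega^2}{2\rho}.\label{max}
\end{align}
We will have $r_u<0$ everywhere. With $m$ the Hawking mass, define
\begin{gather*}
h=-\frac{\Omega^2}{2r_u},\qquad X=\frac\zeta{r_u},\qquad N=1-\frac{2m}r=-\frac{4r_ur_v}{\Omega^2},\\
\varpi=m+\frac{Q^2}{2r},\qquad k=\frac\varpi{r^2}-\frac{Q^2}{r^3},\qquad t=-\log r .
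\end{gather*}
Write $\partial_r=r_u^{-1}\partial_u$, and always take $\partial_v$ at fixed $u$. The equations give
\begin{align}
&\partial_r\log h=\frac{|X|^2}r,\quad \partial_r\phi=\frac Xr,\quad \partial_rQ=-er\im(\phi\bar X),\quad \partial_rA=-\frac{hQ}{r^2},\label{b1}\\
&\partial_r\varpi=\frac{N|X|^2}2+\frac{Q\,\partial_rQ}r,\quad \varpi_v=\frac{|\theta|^2}h+\frac{QQ_v}r,\quad r_v=\frac{hN}2,\quad \frac{r_{uv}}{r_u}=hk,\label{b2}\\
&\partial_r\theta=-\frac h{2r}(NX+ieQ\phi),\qquad D_vX+hkX=-\frac\theta r+\frac{iehQ\phi}{2r},\label{b3}\\
&\partial_r(\partial_v\log\Omega^2)=-\frac{2\re(X\bar\theta)}{r^2}+h\Big(\frac{3Q^2}{r^4}-\frac{2\varpi}{r^3}\Big),\label{b4}\\
&\partial_r\rho_v=2r\,\partial_v\log|\rho_u|=h(1-Q^2/\rho).\label{b5}
\end{align}

\subsection{The initial conditions}

We give smooth data, with $r>0$, on the event horizon $\HH=\{u=0,\ v\ge v_0\}$ and on an ingoing cone $\{v=v_0,\ 0\le u<u_{\max}\}$. We require $r_u<0$ on $\HH$ and normalize $v$ by $h=1$ on $\HH$, so that $v$ is the usual advanced time. By (\ref{ray}), $r_u<0$ and $h\le1$ throughout the maximal development. We take $e\ne0$ and make two assumptions, both on $\HH$.
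\begin{itemize}
\item[(H1)] As $v\to\infty$, $\varpi\to M$, $Q\to Q_\infty$ and $r\to r_+$, where $0<|Q_\infty|<M$ and $r_\pm=M\pm\sqrt{M^2-Q_\infty^2}$.
\item[(H2)] For large $v$, with $q=eQ_\infty$,
\[
0<|\phi|\le\frac Cv,\qquad \Big|D_v\phi-\frac{iq}{r_+}\phi\Big|\le\frac Cv|\phi|,\qquad |D_v^2\phi|\le C .
\]
\end{itemize}
Condition (H2) is a gauge invariant form of (\ref{tail}). It allows the logarithmic factor, and any smooth log-periodic factor without zeros. No smallness is assumed.

We start in the gauge $A=Q_\infty/r_+$ on $\HH$, and write $\Phi(v)=\phi|_\HH$ and $a(v)=|\Phi(v)|$. Then $|\Phi'|\le Ca/v$, and so
\begin{equation}\label{slow}
(v'/v)^{-C}\le a(v')/a(v)\le(v'/v)^C\qquad(v'\ge v).
\end{equation}
On $\HH$, (\ref{max}) and (\ref{b2}) give $\varpi-M=O(1/v)$ and $Q-Q_\infty=O(1/v)$. Since $r_+$ is a repelling point of $r_v=N/2$, integration from infinity gives $r-r_+=O(1/v)$ as well. Conversely, for $\Phi=v^{-p}$ with $p\ge1$ these three ordinary differential equations can be solved from infinity by contraction, so such data exist.

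We say that an outgoing ray $u>0$ \emph{reaches the Cauchy horizon} if it exists for all $v$ and $\inf r>0$ on it. Since $r_u<0$, these rays fill an interval. We call its upper end $u_*$. We say that there is a \emph{junction} if $u_*<u_{\max}$. This holds whenever one ray from the initial cone ends at $r=0$, as the innermost rays of \cite{OP} do.

We use Kommemi's extension principle \cite{Kom}. Suppose that the development contains a coordinate rectangle except possibly its future vertex, that the rectangle has finite volume, and that $r$ is bounded above and away from zero on it. Then the development contains the vertex. Here the volume is finite because $\Omega^2\le2|r_u|$, and $r$ is bounded above. So the solution continues as long as $r$ has a positive lower bound.

\section{The analytic scheme}

\subsection{Domain of integration}

Fix $\gamma\in(\frac12,1)$ and set
\[
\kappa=\frac{r_+-r_-}{2r_-^2},\qquad \omega=\frac q{r_-},\qquad \epsilon=\frac\kappa4,\qquad y=r-r_- .
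\]
A late ingoing ray crosses up to four regions. Region I extends from $\HH$ to the curve $y=v^{-\gamma}$, and there the field is nearly static. Region II extends from that curve to a fixed outgoing ray, and contains the blueshift. Region III continues down to $r=e^{-\epsilon v}$. The last region is treated in section 4.3. The constants $C,c>0$ may change from line to line.

\subsection{The static profile}

Let $N_0=(r-r_+)(r-r_-)/r^2$ and $k_0=N_0'/2$, so that $k_0(r_-)=-\kappa$. On the Reissner--Nordstr\"om background, with $A=Q_\infty/r$, equations (\ref{b3}) are solved by $\phi=f$, $X=rf'$, $\theta=g$ if
\[
(r^2N_0f')'+2iqrf'+iqf=0,\qquad g=\tfrac12rN_0f'+iqf .
\]
The solution that is regular at $r_+$, with $f(r_+)=1$, is
\[
f={}_2F_1\Big(b_+,b_-;1+i\nu_+;\frac{r_+-r}{r_+-r_-}\Big),\quad b_\pm=\tfrac12+iq\pm\sqrt{\tfrac14-q^2},\quad \nu_\pm=\frac{2qr_\pm}{r_+-r_-}.
\]
By Gauss's connection formula, $f=\mathfrak t f_1(y)+\mathfrak r\,\big(\frac y{r_+-r_-}\big)^{i\nu_-}f_2(y)$ near $y=0$. Here $f_{1,2}$ are analytic, $f_{1,2}(0)=1$, and
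\[
\mathfrak t=\frac{\Gamma(1+i\nu_+)\Gamma(i\nu_-)}{\Gamma(1+i\nu_+-b_+)\Gamma(1+i\nu_+-b_-)},\qquad
\mathfrak r=\frac{\Gamma(1+i\nu_+)\Gamma(-i\nu_-)}{\Gamma(b_+)\Gamma(b_-)} .
\]
For $q\neq0$ we have $0<\re b_\pm<1$, so neither coefficient vanishes. Consequently
\begin{equation}\label{prof}
|f|+y|f'|+y^2|f''|+|g'|\ls1,\qquad g(r_-)=iq\mathfrak t\ne0,\qquad \lim_{y\to0}y|f'|=|\nu_-\mathfrak r|\ne0 .
\end{equation}

\subsection{The nearly static region}

Comparison with the linear problem near timelike infinity was used in \cite{KV}. For our tails it can be done with a single barrier function.

\begin{lemma}\label{L1}
There are $u_0>0$ and $v_1$ such that, in $\mathrm I=\{u\le u_0,\ v\ge v_1,\ y\ge v^{-\gamma}\}$,
\begin{gather}
|h-1|+|\varpi-M|+|Q-Q_\infty|+|A-Q_\infty/r|\ls1/v,\label{geo}\\
|\phi-\Phi f|\ls\frac a{vy},\qquad |X-\Phi rf'|\ls\frac a{vy^2},\qquad|\theta-\Phi g|\ls\frac{a\log v}v,\label{diff}
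\end{gather}
and $\partial_v\log\Omega^2=k_0(r)+O(1/v)$.
\end{lemma}

\begin{proof}
Call the differences in (\ref{diff}) $\delta\phi$, $\delta X$ and $\delta\theta$. On $\HH$, $\delta\phi$ and $\delta\theta$ are $O(a/v)$. We make the bootstrap assumption
\[
|\delta X|\le BE,\qquad E=\frac a{vy^2}\,e^{\Lambda(r_+-r)} .
\]
It implies $|X|\ls a/y$ and $|\phi|\ls a$, with constants depending on $B$ and $\Lambda$. By (\ref{b1}) and (\ref{b2}), $h$, $Q$ and $\varpi$ then differ from their horizon values by $O(a^2/y)=o(1/v)$. So for large $v_1$, (\ref{geo}) holds with a constant independent of $B$ and $\Lambda$. Subtracting the static equations gives, again with such constants,
\begin{gather}
\partial_r\delta\phi=\frac{\delta X}r,\qquad|\partial_r\delta\theta|\ls y|\delta X|+|\delta\phi|+\frac a{vy},\label{d1}\\
|D_v\delta X+hk\,\delta X|\ls|\delta\theta|+|\delta\phi|+\frac a{vy^2}.\label{d2}
\end{gather}
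The integral of $E\,|dr|$ from $\HH$ along an ingoing ray is at most $E/\Lambda$. Hence the left side of (\ref{d2}) is at most $C_0(1+B/\Lambda)E$. On the other hand,
\[
hk+\partial_v\log E=\frac{r_+-r}{2r^2}+\frac{y(2r_+-r)}{2r^3}-\frac{\Lambda N_0}2+o(1)\ge c_0>0 ,
\]
because $r\le r_++O(1/v)$. The constants $C_0,c_0$ do not depend on $B$ or $\Lambda$. For $\Lambda=4C_0/c_0$ and $B\ge\Lambda$ we get
\[
\partial_v(|\delta X|/E)\le-c_0\,(|\delta X|/E-B/2).
\]
On $\HH$, $k\to k_0(r_+)>0$, so (\ref{d2}) and (\ref{slow}) give $\delta X=O(a/v)$ there without any bootstrap. Choose $B$ so that $|\delta X|\le BE/4$ on $\HH$ for all large $v$. Then choose $v_1$ large, and finally $u_0$ so small that $|\delta X|\le BE/2$ at $v=v_1$. Outgoing rays cannot enter I through $y=v^{-\gamma}$, since $r_v=-(\kappa+o(1))v^{-\gamma}$ there. Thus $|\delta X|\le BE/2$ throughout, which closes the bootstrap. The other bounds follow by integrating (\ref{d1}) and (\ref{b4}).
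\end{proof}

\subsection{The blueshift region}

The next lemma collects everything that we need later about a single outgoing ray. Its bound on $h$ comes from $\mathfrak r\ne0$. The use of a reflection coefficient to force mass inflation goes back to \cite{LOS}, for a neutral field.

\begin{lemma}\label{L2}
There are arbitrarily small $u_1>0$ such that the ray $u=u_1$ reaches the Cauchy horizon and has the following properties. In the gauge with $A=0$ on this ray there is a function $\beta(v)$, with $|\beta|=r_-|\mathfrak t|a$, such that on the ray
\begin{gather}
\theta=\beta'+O(v^{-\gamma}a),\qquad \beta'=\big(i\omega+O(v^{-\gamma})\big)\beta,\label{beta}\\
\lambda(v):=-\rho_v=\Big(\frac2\kappa+o(1)\Big)\omega^2|\beta|^2,\qquad \log h=-\kappa v+O(v^{1-\gamma}).\label{lam}
\end{gather}
On the same ray $\phi$ and $X$ are bounded, and $|Q|+|D_v\theta|\ls v^C$.
\end{lemma}

\begin{proof}
\emph{Coordinates.} Every ray $0<u\le u_0$ leaves I. Indeed, it cannot remain near $r_+$, where $|r_u|$ grows exponentially by (\ref{b2}), and away from $r_+$ we have $r_v\le-cy$. Let $s$ be the value of $v$ at which it leaves. Then $s$ increases to infinity as the ray approaches $\HH$. Within this proof we relabel the rays by $u=-s$, and we put $\mathrm{II}=\{s_0\le s\le v\}$ with $s_0$ large. At $v=s$, Lemma \ref{L1} and (\ref{prof}) give
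\begin{gather*}
-r_u\asymp-r_v\asymp\Omega^2\asymp s^{-\gamma},\qquad |\phi|\ls a,\qquad|\zeta|\asymp a,\\
\theta=iq\mathfrak t\Phi+O(v^{-\gamma}a),\qquad \partial_v\log\Omega^2=-\kappa+O(v^{-\gamma}),\qquad eA=\omega+O(v^{-\gamma}).\tag{$*$}
\end{gather*}

\emph{Propagation.} We show that $(*)$ holds in all of II. Assume as a bootstrap that $r\ge r_-/2$, $\partial_v\log\Omega^2\le-\kappa/2$ and $|\theta|\le2|q\mathfrak t|a$. By (\ref{slow}) and (\ref{max}), $|\phi|/a+|Q|\ls(1+v-s)^C$. Put $\EE=s^{-\gamma}e^{-\kappa(v-s)/4}$. Then
\[
\Omega^2(1+Q^2)\ls\EE,\qquad \Omega^2|Q\phi|\ls a\EE,\qquad \int_{s_0}^v(1+v-s)^C\EE\,ds\ls v^{-\gamma}.
\]
Integrating (\ref{ray}), (\ref{e1}) and (\ref{wave}) in $v$ gives
\[
0<-r_v\ls\EE+a(v)^2,\qquad |r_u|\ls s^{-\gamma},\qquad |\zeta|\ls a(s)+s^{-\gamma}\int_s^va .
\]
In particular $|\zeta|\ls a(v)(1+v-s)^C$. Since $a\ls1/v$, also $\int_{s_0}^v|\zeta|\,ds\ls v^{1-\gamma}$. We now integrate (\ref{wave}), (\ref{e2}) and (\ref{max}) in $u$. The changes in $\theta$, $\partial_v\log\Omega^2$ and $A$ are respectively
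\[
O(av^{-\gamma}+a^2v^{1-\gamma}),\qquad O(v^{-\gamma}+av^{1-\gamma}),\qquad O(v^{-\gamma}).
\]
This proves $(*)$. Also $r=r_-+O(s^{-\gamma})$, so the bootstrap closes for large $s_0$.

Define $\beta=r_-\mathfrak t\Phi$, and let it transform like $\phi$ under changes of gauge. By $(*)$, $D_v\beta=(i\omega+O(v^{-\gamma}))\beta$ and $\theta=D_v\beta+O(v^{-\gamma}a)$ in II. This is (\ref{beta}). On a fixed ray, (\ref{ray}) gives
\[
-r_v=O(\Omega^2)+\int_s^v\frac{\Omega^2(v)}{\Omega^2(v')}\,\frac{|\theta|^2}r(v')\,dv'=(1+o(1))\frac{|\theta|^2}{\kappa r},
\]
by $(*)$, (\ref{slow}) and dominated convergence. This is the first part of (\ref{lam}).

\emph{The reflected wave.} From (\ref{wave}) and the bounds above,
\[
|D_v(\zeta+r_u\beta/r)|\ls s^{-\gamma}v^{-\gamma}a+a\EE .
\]
So $|\zeta|$ differs from its value at $v=s$ by at most
\begin{equation}\label{zerr}
Cs^{-\gamma}\Big(a(s)+a(v)+\int_s^\infty v'^{-\gamma}a(v')\,dv'\Big).
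\end{equation}
Since $v^{1/2}a\to0$, there are arbitrarily large $s_1$ such that the maximum of $v^{1/2}a$ on $[s_1,\infty)$ is attained at $s_1$. For $s_1\le s\le s_1+1$, the quantity (\ref{zerr}) is $O(s^{1-2\gamma}a(s))=o(a(s))$. On this band of rays we therefore have $|\zeta|\asymp a(s)$ for all $v\ge s$.

Let $u_1$ be the ray $s=s_1$. On the band, $\log\Omega^2=-\kappa v+O(v^{1-\gamma})$. Integrating (\ref{ray}) across the band gives
\[
\frac1{h(u_1,v)}\ge\int\frac{2|\zeta|^2}{r\Omega^2}\,du\ge e^{\kappa v-Cv^{1-\gamma}} .
\]
The opposite bound follows from $h\gtrsim\Omega^2$. This completes (\ref{lam}).

\emph{The remaining bounds.} By (\ref{b5}), $r_u$ now has a non-zero limit on $u_1$, so $X$ is bounded there. The field is bounded because $D_v(\phi-\beta/r)=O(v^{-\gamma}a)$ is integrable. Finally, apply $D_v$ to the first equation in (\ref{wave}). Use $[D_u,D_v]=ieQ\Omega^2/2\rho$, and substitute for $r_{vv}$, $D_v\zeta$ and $Q_v$ from (\ref{ray})--(\ref{max}). Since $\Omega^2\le2|r_u|$, the result is $|D_uD_v\theta|\ls v^C(|r_u|+|\zeta|)$ in I and II. Integration from $\HH$, where (H2) applies, gives $|D_v\theta|\ls v^C$.
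\end{proof}

By (\ref{beta}), the phase of $D_v\phi$ keeps turning at the rate $\omega\ne0$. This is why (\ref{vdm}) fails. From now on we use the gauge of Lemma \ref{L2}.

\subsection{The contracting region}

Let III be the part of the development where $u\ge u_1$, $v\ge v_2$ and $r\ge e^{-\epsilon v}$. We call a quantity \emph{negligible} if it is $O(e^{-cv})$ for some $c>0$. Recall that $v^{-C}\ls\lambda\ls v^{-2}$. As in \cite{V23}, the Raychaudhuri equation controls the charge terms.

\begin{lemma}\label{L3}
Let $v_2$ be large. For each $n$, the quantities
\[
hr^{-3}(1+|\phi|+|Q|)^n,\qquad 1+\rho_v/\lambda,\qquad \partial_v\log|\rho_u|,\qquad A
\]
are negligible in $\mathrm{III}$, with constants that depend only on the solution on $u=u_1$. Within $\{u\ge u_1,\ v\ge v_2\}$, the past of a point of $\mathrm{III}$ lies in $\mathrm{III}$. The rays $u_1\le u<u_*$ lie in $\mathrm{III}$ for $v\geq v_2$, and on them
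\begin{equation}\label{low}
\rho\ge\frac12\int_v^\infty\lambda\ge2e^{-2\epsilon v}.
\end{equation}
\end{lemma}

\begin{proof}
Along an ingoing ray let $G=\log(h(u_1,v)/h)=\int|X|^2dt$. The range of $t$ is $O(v)$, so $\int|X|\,dt\ls(vG)^{1/2}$. By (\ref{b1}), $|\phi|+|Q|\ls v^C(1+G)$. Now $e^{-G}(1+G)^n$ is bounded and $r^{-3}\le e^{3\kappa v/4}$, so the first quantity is negligible by (\ref{lam}). The other three follow from (\ref{b5}) and (\ref{b1}).

Take $v_2$ so large that $\lambda/2\le-\rho_v\le2\lambda$ in III and $\lambda\ge8\epsilon e^{-2\epsilon v}$. Then $\rho-e^{-2\epsilon v}$ increases towards the past along both families of rays, which proves the second claim. A ray with $u_1\le u<u_*$ lies in III for large $v$, and hence for all $v\ge v_2$. Integrating $\rho_v$ gives (\ref{low}).
\end{proof}

\subsection{Gradients near the junction}

Suppose now that there is a junction. By (\ref{ray}), the minimum of $r$ on an outgoing segment is attained at an endpoint. So (\ref{low}) and the extension principle show that the ray $u_*$ exists for all $v$ and also satisfies (\ref{low}). Moreover
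\begin{equation}\label{end}
\rho(u_*,v)\to0\qquad(v\to\infty).
\end{equation}
Otherwise the integrable bound $|\rho_v|\le2\lambda$ would let slightly later rays reach the Cauchy horizon.

Fix $u_2>u_*$ such that $(u_2,v_2)$ is in III, and restrict attention to $u_1\le u\le u_2$, $v\ge v_2$. This domain is trapped, by (\ref{ray}). Lemma \ref{L3} gives $|\rho_u|\asymp1$ in III. By (\ref{end}), each late ingoing ray therefore reaches $r=e^{-\epsilon v}$, at a value of $u$ that tends to $u_*$.

We introduce
\begin{gather*}
L=-\frac r{r_u}D_u,\qquad \bar L=-\frac r{r_v}D_v,\qquad T=\frac{\bar L-L}{2\rho}=\frac{D_u}{\rho_u}-\frac{D_v}{\rho_v},\\
Z=\frac\theta{r_v},\qquad S=T\phi=\frac{X-Z}{2\rho},\qquad W=\frac{\Omega^2}{\rho_u\rho_v}=\frac h{r|\rho_v|},\qquad Y=(Q^2-\rho)W .
\end{gather*}
On gauge invariant functions $D$ means $\partial$. We have $Lt=\bar Lt=1$ and $Tr=0$. Equations (\ref{e1}) and (\ref{ray})--(\ref{max}) become
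\begin{gather}
LZ=X-Z+YZ-ie\rho QW\phi,\qquad \bar LX=Z-X+YX+ie\rho QW\phi,\label{XZ}\\
L\log W=1-|X|^2+Y,\qquad \bar L\log W=1-|Z|^2+Y,\label{W}\\
L\log|\rho_v|=\bar L\log|\rho_u|=-Y,\qquad L\phi=-X,\qquad LQ=e\rho\im(\phi\bar X).\label{rest}
\end{gather}
The spatial derivatives of the coefficients are
\begin{equation}\label{Tco}
\begin{gathered}
T\log W=\re\big(S(\bar X+\bar Z)\big),\qquad TQ=-\tfrac e2\im\big(\phi(\bar X+\bar Z)\big),\\
TY=Y\,T\log W+2QW\,TQ .
\end{gathered}
\end{equation}
The commutators are $[L,T]=[\bar L,T]=YT+ieQW$. Hence
\begin{equation}\label{comm}
\begin{aligned}
L(TZ)&=TX-TZ+2Y\,TZ+(TY+ieQW)Z-ie\rho\,T(QW\phi),\\
\bar L(TX)&=TZ-TX+2Y\,TX+(TY+ieQW)X+ie\rho\,T(QW\phi),\\
LS&=YS-TX+ieQW\phi .
\end{aligned}
\end{equation}

Both (\ref{XZ}) and (\ref{comm}) obey a maximum principle. Suppose that
\[
|LZ'-X'+Z'|\le F(t),\qquad|\bar LX'-Z'+X'|\le F(t)
\]
in a compact region swept out by null segments. Suppose that $|Z'|\le M_0$ where the ingoing segments start, and $|X'|\le M_0$ where the outgoing ones start. Then
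\begin{equation}\label{mp}
\max(|X'|,|Z'|)\le M_0+\int_{t_{\min}}^tF .
\end{equation}
To see this, add $\delta(1+t-t_{\min})$ to the right side and consider a point of equality with least $t$. If the larger quantity there is $|Z'|$, then $L|Z'|\le|X'|-|Z'|+F\le F$, whereas reaching the bound requires $L|Z'|\ge F+\delta$. The other case is the same.

\begin{lemma}\label{L4}
In $\mathrm{III}\cap\{u\le u_2\}$ the quantities $X,Z,\phi,Q,S,TX,TZ$ are $O(v^C)$. For the first four, the constants depend only on the solution on $u=u_1$ and on $\sup_{v=v_2}|X|$.
\end{lemma}

\begin{proof}
By Lemma \ref{L2} and (\ref{ray}), $Z$, $S$ and $TZ$ are $O(v^C)$ on $u=u_1$. On $v=v_2$, $X$ and $TX$ are bounded. By Lemma \ref{L3}, $W(1+|\phi|+|Q|)^n$ is negligible. Negligible quantities are $O(e^{-ct})$, because $t\le\epsilon v$.

Apply (\ref{mp}) and Gr\"onwall's inequality to (\ref{XZ}) in the past of a given point. This bounds $X$ and $Z$, and (\ref{rest}) then bounds $\phi$ and $Q$. By (\ref{Tco}), all terms of (\ref{comm}) that contain $W$ or $Y$ are now $O(e^{-ct})(1+|S|+|TX|+|TZ|)$. Integrating the equation for $S$ costs only a factor $1+|t|$. A second use of (\ref{mp}) and Gr\"onwall's inequality finishes the proof.
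\end{proof}

\section{Results}

\subsection{The Cauchy horizon}

\begin{theorem}\label{T1}
Assume \textup{(H1)} and \textup{(H2)}. Then $u_*>0$. For every $0<u<u_*$ and every $\gamma\in(\frac12,1)$, as $v\to\infty$,
\[
r|D_v\phi|=(|q\mathfrak t|+o(1))\,a,\qquad -rr_v=\Big(\frac{|q\mathfrak t|^2}\kappa+o(1)\Big)a^2,\qquad \log m=\kappa v+O(v^{1-\gamma}).
\]
The metric extends continuously to the Cauchy horizon, and $r$ is strictly decreasing along it.
\end{theorem}

\begin{proof}
Lemma \ref{L2} gives $u_*>0$. Choose $u_1<u<u'<u_*$. On $[u_1,u']\times[v_2,\infty)$, Lemma \ref{L3} gives $r\asymp|r_u|\asymp1$ and $|r_v|\ls a^2$, and shows that $r$ and $r_u$ converge uniformly. Let $\hat\zeta(v)$ be the maximum of $|\zeta|$ over $[u_1,u']$. By (\ref{wave}) and (\ref{beta}),
\[
|\theta-\theta(u_1,v)|\ls a^2(1+\hat\zeta),\qquad |\partial_v(\zeta+r_u\beta/r)|\ls v^{-\gamma}a+a^2\hat\zeta .
\]
Gr\"onwall's inequality shows that $\hat\zeta$ is bounded, and then $\zeta$ converges uniformly. So do $X$ and $h/h(u_1,v)=\exp(-\int|X|^2dt)$, the latter to a positive limit.

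The three formulas now follow from (\ref{beta}), (\ref{lam}), Lemma \ref{L3} and the identity $2m=r+|\rho_v|/h$. The coordinate $\int h(u_1,v)\,dv$ has finite range. In it $\Omega^2$ becomes $2|r_u|h/h(u_1,v)$, which has a continuous positive limit.
\end{proof}

For $a\asymp1/v$ the second formula is the law $r_v\sim v^{-2}$ measured in \cite{OP}. The third shows that the mass inflation exponent is exactly $\kappa$ on every ray, however far the horizon has contracted. The continuity statement is of the kind proved in \cite{V18,KV}, and is included to show that the singularity is weak.

\subsection{The imprint of the tail}

Suppose that there is a junction. Let $\hat X(\bar v)$ be the value of $X$ on the ray $v=\bar v$ at $t=t_1:=\epsilon\bar v/2$. Define
\[
e^{i\vartheta(v)}=-e^{i\pi\sgn(\omega)/4}\frac{\beta}{|\beta|},\qquad R^2=\frac{2\kappa}{\pi|\omega|}=\frac{r_+-r_-}{\pi|q|r_-}.
\]
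By (\ref{beta}), $\vartheta'=\omega+O(v^{-\gamma})$.

\begin{proposition}\label{P1}
There is $\Psi_0\in\mathbb C$ such that $\hat X(\bar v)=\Psi_0+Re^{i\vartheta(\bar v)}+o(1)$ as $\bar v\to\infty$.
\end{proposition}

In region III the wave equation is close to the Euler--Poisson--Darboux equation. We use a perturbed form of its Abel integral solution, which is familiar from colliding plane waves \cite{Yur,HE}.

\begin{proof}
Let $P=(\bar u,\bar v)$ be the point with $r=e^{-\epsilon\bar v}$, and put
\[
U(u)=\rho(u,\bar v)-\rho(P),\qquad V(v)=\rho(\bar u,v)-\rho(P).
\]
Fix $v_3\ge v_2$, let $\bar v$ be large, and consider the region
\[
\{u_1\le u\le\bar u,\ \ v_3\le v\le\bar v,\ \ t\le t_1\}\subset\mathrm{III}.
\]
There $\rho(P)/\rho\le e^{-\epsilon\bar v}$. So Lemma \ref{L3} and (\ref{slow}) give
\begin{equation}\label{UV}
\frac{\rho_u}{U'},\ \frac{\rho_v}{V'},\ \frac{U+V}\rho=1+O(e^{-cv}),\qquad |V'|\asymp a^2,\qquad V\gtrsim a^2\mu,
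\end{equation}
where $\mu=\min(v,\bar v-v)$.

\emph{An almost closed form.} Let
\[
w=\sqrt{U/V}\,D_v\phi\,dv-\sqrt{V/U}\,D_u\phi\,du .
\]
By (\ref{wave}), $2\sqrt{UV}\,dw$ equals $du\wedge dv$ times
\[
\Big(U'-\frac{U+V}\rho\rho_u\Big)D_v\phi+\Big(V'-\frac{U+V}\rho\rho_v-2ieAV\Big)D_u\phi+(U-V)\frac{ieQ\Omega^2\phi}{2\rho}.
\]
Insert $D_u\phi=X\rho_u/2\rho$, $D_v\phi=Z\rho_v/2\rho$ and $\Omega^2=W\rho_u\rho_v$. Lemmas \ref{L3} and \ref{L4} give
\[
|dw|\ls e^{-cv}\frac{|dU\,dV|}{(U+V)\sqrt{UV}} .
\]
For $v\le\bar v-1$, integration in $U$ leaves at most $\pi e^{-cv}|V'|V^{-1}dv\ls e^{-cv}dv$. The part $v\ge\bar v-1$ contributes $O(\bar ve^{-c\bar v})$, since $U+V\gtrsim e^{-\epsilon\bar v}$. Thus $\int|dw|\ls e^{-cv_3}$.

\emph{The future boundary.} The sides $U=0$ and $V=0$ contribute nothing to Stokes' formula, as one sees by cutting off at $U,V=\delta$ and letting $\delta\to0$. The arc $t=t_1$ lies in $v\ge\bar v-1$, by (\ref{UV}). On it $\rho=e^{-\epsilon\bar v}$ and $\int|\rho_v|dv\ls\rho$. So by Lemma \ref{L4}, $X$ and $Z$ differ from $\hat X$ by negligible amounts there. Up to negligible relative errors, $dU=-dV$ on the arc and $V$ runs from $0$ to $\rho$. The integral of $w$ over the arc is therefore
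\[
\frac{\hat X}{2\rho}\int_0^\rho\Big(\sqrt{\frac{\rho-V}V}+\sqrt{\frac V{\rho-V}}\Big)dV+o(1)=\frac\pi2\hat X+o(1).
\]
Stokes' formula gives $\frac\pi2\hat X=I_1+I_2+O(e^{-cv_3})+o(1)$, where
\[
I_1=-\int_{v_3}^{\bar v}\sqrt{\frac{U(u_1)}{V}}\,D_v\phi(u_1,v)\,dv,\qquad
I_2=-\int_{u_1}^{\bar u}\sqrt{\frac{V(v_3)}U}\,D_u\phi(u,v_3)\,du .
\]

\emph{The ingoing side.} As $\bar v\to\infty$ we have $\bar u\to u_*$ and $V(v_3)\to\rho(u_*,v_3)$. For $u<u_*$ we have $U(u)\to\rho(u,\infty)>0$. The bound $U\gtrsim\bar u-u$ gives uniform integrability. So $I_2$ tends to a limit $I(v_3)$.

\emph{The outgoing side.} Put $b=\beta/r(u_1,v)$. By (\ref{beta}), $D_v\phi=b'+O(v^{-\gamma}a)$. By (\ref{UV}), the error term contributes at most
\[
C\int_{v_3}^{\bar v}v^{-\gamma}\mu^{-1/2}dv\ls v_3^{1/2-\gamma}.
\]
Fix $n\geq1$ and integrate $b'/\sqrt V$ by parts on $[v_3,\bar v-n]$. Since $|b|V^{-1/2}\ls\mu^{-1/2}$ and $|bV'|V^{-3/2}\ls\mu^{-3/2}$, this interval contributes $O(v_3^{-1/2}+n^{-1/2})$. For $v=\bar v-x$ with $0\le x\le n$ we have
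\[
b'=(1+o(1))\,i\omega\,b(\bar v)e^{-i\omega x},\qquad V=(1+o(1))\lambda(\bar v)\,x .
\]
Also $U(u_1)/\rho(u_1,\bar v)\to1$. By (\ref{lam}), the last interval thus contributes
\[
-i\sgn(\omega)\sqrt{\frac\kappa2}\,\frac{\beta(\bar v)}{|\beta(\bar v)|}\int_0^n\frac{e^{-i\omega x}}{\sqrt x}\,dx+o(1)
=\frac\pi2Re^{i\vartheta(\bar v)}+O(n^{-1/2})+o(1).
\]
Here we used $\int_0^\infty x^{-1/2}e^{-i\omega x}dx=\sqrt{\pi/|\omega|}\,e^{-i\pi\sgn(\omega)/4}$. Since $n$ is arbitrary,
\begin{equation}\label{cauchy}
\limsup_{\bar v\to\infty}\Big|\hat X-Re^{i\vartheta}-\frac2\pi I(v_3)\Big|\le Cv_3^{1/2-\gamma}.
\end{equation}
The constant is independent of $v_3$. So $\hat X-Re^{i\vartheta}$ satisfies Cauchy's criterion.
\end{proof}

The amplitude of the tail cancels for a simple reason. The field enters $I_1$ through the ratio $\beta/\sqrt\lambda$, and $\lambda$ is proportional to the energy flux of that same field.

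\subsection{The spacelike singularity}

By the Kasner exponents at the end of an ingoing ray we mean the limits, along the ray, of the principal curvatures of the hypersurfaces $r=\mathrm{const}$ divided by their sum. Let $\Xi=\Psi_0+Re^{i\vartheta}$, as in (\ref{circle}).

\begin{theorem}\label{T2}
Assume \textup{(H1)}, \textup{(H2)} and $u_*<u_{\max}$. For every $\eta>0$, the following hold for all sufficiently large $v$ with $|\Xi(v)|\ge\eta$.
\begin{itemize}
\item[(a)] The ingoing ray $v$ ends at $r=0$, at a point $u_S(v)$ that tends to $u_*$. On every interval of such $v$ these points form a spacelike curve: $u_S$ is Lipschitz and $-u_S'\asymp a^2$.
\item[(b)] Along the ray, $rD_u\phi/r_u$ and $rD_v\phi/r_v$ have a common limit $\Psi(v)$, and $Q$ has a limit $Q_S(v)$. The Kasner exponents are
\begin{equation}\label{kasner}
p_1=\frac{|\Psi|^2-1}{|\Psi|^2+3},\qquad p_2=p_3=\frac2{|\Psi|^2+3}.
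\end{equation}
\item[(c)] If $Q_S(v)\ne0$, then $|\Psi|>1$ and
\[
\Psi=\Xi\,\max(1,|\Xi|^{-2})+o(1).
\]
If $Q_S(v)=0$, then $\Psi=\Xi+o(1)$. The errors tend to zero as $v\to\infty$.
\end{itemize}
In addition, the radius of the Cauchy horizon tends to zero as $u\uparrow u_*$, and every outgoing ray slightly beyond $u_*$ ends at $r=0$ at finite $v$.
\end{theorem}

The last sentence is close to the exclusion of null segments with $r=0$ in \cite{V25a}. The inversion $|\Psi|\mapsto1/|\Psi|$ is known for homogeneous interiors \cite{HHKS,LV}, and for inhomogeneous solutions with a neutral field \cite{Li}. As in \cite{Li}, we reduce the problem to ordinary differential equations along a causal curve. We need a version that is uniform as $v\to\infty$ and that allows $|\Xi|=1$ and $Q=0$.

\begin{proof}
Fix a large $\bar v$ with $\alpha:=|\Xi(\bar v)|\ge\eta$. Let $P$ be a point of the ray $v=\bar v$ with $t_P>t_1$ and $u_P\le u_2$. For $t_1\le t\le t_P$, let $\Sigma_t$ be the level set of $t$ in the past of $P$. Put
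\[
\hat z(t)=\max_{\Sigma_t}(Q^2+\rho)W ,
\]
so that $|Y|\le\hat z$. We move $P$ along the ray under the bootstrap assumption
\begin{equation}\label{boot}
\int_{t_1}^{t_P}\hat z\,dt\le K:=1+2\log(1+\eta^{-2}).
\end{equation}
Below, constants may depend on $\eta$ but not on $\bar v$ or $P$. The symbol $o(1)$ refers to $\bar v\to\infty$, uniformly in $t$.

\emph{Step 1: the slices are short.} By (\ref{rest}), $|\rho_v|$ changes by at most a factor $e^K$ along ingoing segments. The same holds for $|\rho_u|$ along outgoing ones. Projecting $\Sigma_t$ onto the outgoing ray through $P$ gives
\begin{equation}\label{short}
\int_{\Sigma_t}|\rho_v|\,dv\le e^Ke^{-2t}.
\end{equation}
The left side is the parameter length of $\Sigma_t$ as an integral curve of $T$.

The part of $\Sigma_{t_1}$ with $v\ge\bar v-1$ lies in III, where $|\rho_v|\gtrsim\bar v^{-C}$. By (\ref{short}), that part is all of $\Sigma_{t_1}$. Lemmas \ref{L3} and \ref{L4} therefore apply on $\Sigma_{t_1}$. There $W$ is negligible and $\phi,Q,S,TX,TZ$ are $O(t_1^C)$. By Proposition \ref{P1} and (\ref{short}), $|X|$ and $|Z|$ equal $\alpha+o(1)$ there. It also follows that $|\rho_u|\asymp1$ and $|\rho_v|\asymp a^2$ on all the slices. Hence $u_P=u_*+o(1)<u_2$.

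\emph{Step 2: amplitudes.} By (\ref{W}) and (\ref{boot}), $W\le e^t$. As long as $|\phi|+|Q|\le e^{t/4}$ we have $\rho W|Q\phi|\le e^{-t/2}$. Then (\ref{XZ}), (\ref{mp}) and (\ref{boot}) bound $X$ and $Z$, and (\ref{rest}) improves the bound on $\phi$ and $Q$. By continuity,
\[
|X|+|Z|\ls1,\qquad|\phi|+|Q|\ls t^C,\qquad \rho W\le e^{-t}.
\]

\emph{Step 3: gradients.} Let $F(t)=\max_{\Sigma_t}\max(|TX|,|TZ|)+\max_{\Sigma_t}|S|$. By (\ref{Tco}),
\[
|TY|+|QW|\ls\hat z|S|+t^Ce^t,\qquad \rho|T(QW\phi)|\ls t^Ce^{-t}(1+|S|).
\]
So (\ref{comm}) and (\ref{mp}) give
\[
F(t)\le F(t_1)+\int_{t_1}^t\Big[\big(1+C\hat z+C\tau^Ce^{-\tau}\big)F+C\tau^Ce^\tau\Big]d\tau .
\]
Hence $F\ls t^Ce^t$. Because $\rho=e^{-2t}$, we obtain
\begin{equation}\label{avtd}
|X-Z|+\rho|TX|\ls t^Ce^{-t}.
\end{equation}
By (\ref{short}), $\log W$ varies by $O(t^Ce^{-t})$ across $\Sigma_t$, and $Q^2$ varies by $O(t^Ce^{-2t})$. If $z(t)$ is the value of $Q^2W$ on the ray $v=\bar v$, it follows that
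\begin{equation}\label{zz}
\hat z\le2z+O(e^{-t/2}).
\end{equation}

\emph{Step 4: motion along the ray.} Use $L=\bar L-2\rho T$ in (\ref{XZ}), and put $\xi=|X|$. By (\ref{avtd}), (\ref{W}) and (\ref{rest}),
\begin{equation}\label{ode}
\frac{dX}{dt}=zX+O(e^{-t/2}),\qquad \frac{dz}{dt}=z(1-\xi^2+z)+O(e^{-t/2})(1+z).
\end{equation}
Initially $X=\Xi+o(1)$ and $z=o(1)$. Since $z\ge0$, we have $\xi\ge\alpha-o(1)$, and the argument of $X$ changes by $o(1)$. Without the error terms, (\ref{ode}) conserves
\[
J=\frac{1+\xi^2+z}\xi .
\]
With them, $dJ/dt=O(e^{-t/2})J$. So $J=\alpha+\alpha^{-1}+o(1)$. Since $\xi\le J$,
\[
\int_{t_1}^{t_P}z\,dt=\log\frac{\xi(t_P)}\alpha+o(1)\le\log(1+\eta^{-2})+o(1).
\]
Together with (\ref{zz}), this improves (\ref{boot}). By the extension principle, the ray continues to $t=\infty$.

By Step 1, the level curves of $r$ have slope $du/dv=-\rho_v/\rho_u\asymp-a^2$, uniformly as $r\to0$. Their limit is the graph of $u_S$, which proves (a).

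\emph{Step 5: the limits.} Since $z$ is integrable, $X$ has a limit $\Psi$, and $Z\to\Psi$ by (\ref{avtd}). The charge converges by (\ref{rest}). Since $J$ converges, so does $z$, and its limit must be zero. Hence $Y\to0$ and
\begin{equation}\label{inv}
|\Psi|+|\Psi|^{-1}=\alpha+\alpha^{-1}+o(1).
\end{equation}
The vector field $\mathbf n=(L+\bar L)/2$ is normal to $r=\mathrm{const}$. The vector field $T$ has squared length $W$, and $[\mathbf n,T]=YT$. The principal curvatures are therefore proportional to
\[
\big(\tfrac12\mathbf n\log W-Y,\,-1,\,-1\big)\longrightarrow\big(\tfrac12(1-|\Psi|^2),\,-1,\,-1\big).
\]
This proves (b).

If $Q_S=0$, then $|Q|\ls t^Ce^{-2t}$ by (\ref{rest}). So $\int z\,dt=o(1)$ and $\Psi=\Xi+o(1)$. If $Q_S\ne0$, then $W\to0$. Suppose that in this case $|\Psi|\le1$. Then (\ref{ode}) gives $\xi\le1+O(e^{-t/2})$, and (\ref{W}) gives $L\log W\ge-Ce^{-t/2}$. This contradicts $W\to0$. So $|\Psi|>1$, and (\ref{inv}) gives $|\Psi|=\max(\alpha,\alpha^{-1})+o(1)$. This proves (c).

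Finally, $\rho(u,\infty)\le\rho(u,v)$ and (\ref{end}) show that the radius of the Cauchy horizon tends to zero. Take $\eta=R$. Since $|\Xi|\ge R$ at some time in every period of $\vartheta$, each $u\in(u_*,u_2]$ exceeds $u_S(v)$ for some $v$. So the ray $u$ ends at finite $v$, and $r\to0$ there by the extension principle.
\end{proof}

\subsection{Behavior of the Kasner exponents}

In each period of $\vartheta$, $|\Xi|$ takes every value between $\big||\Psi_0|-R\big|$ and $|\Psi_0|+R$. Theorem \ref{T2} and (\ref{inv}) therefore give the following.

\begin{corollary}
Under the assumptions of Theorem \ref{T2}, the Kasner exponents do not converge to $(1,0,0)$ at the junction. If $\Psi_0\ne0$ they have no limit at all. If $|\Psi_0|\ne R$, the whole boundary $r=0$ near the junction is spacelike, and its exponents stay a positive distance from $(1,0,0)$. If $|\Psi_0|>R+1$, then
\[
\limsup_{v\to\infty}|\Psi|-\liminf_{v\to\infty}|\Psi|=2\sqrt{\frac{r_+-r_-}{\pi|eQ_\infty|\,r_-}} .
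\]
\end{corollary}

It remains to check that these cases occur. Unlike the radius, the center of the circle depends on the matter that fell in earlier.

\begin{proposition}
Take any horizon data satisfying \textup{(H1)} and \textup{(H2)}, and any $X_0\in\mathbb C$. On sufficiently late ingoing cones there are smooth data that produce a junction, with $\Psi_0$ as close to $X_0$ as we wish.
\end{proposition}

\begin{proof}
Start from any solution with these horizon data. Fix $u_1$ as in Lemma \ref{L2} and let $r_1=r(u_1,\infty)$. For large $v_3$, keep the data on $\{v=v_3,\ u\le u_1\}$. Continue them smoothly over all smaller $r>0$ by prescribing $X(r)$ and solving the radial equations in (\ref{b1}) and (\ref{b2}). Since $X$ is bounded on $u_1$, we can keep $X$ bounded independently of $v_3$ and have $X=X_0$ for $r\le r_1/2$. The solution for $u\le u_1$ is unchanged. By (\ref{low}), rays that start at small enough $r$ do not reach the Cauchy horizon, so there is a junction.

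Apply Proposition \ref{P1} with $v_2=v_3$. The constant in (\ref{cauchy}) involves only the ray $u_1$ and the bounds on $X,Z,\phi,Q$ in Lemma \ref{L4}. It is therefore uniform over this family of data. By (\ref{UV}),
\[
I(v_3)=\int_0^{r_1^2}X\sqrt{\frac{V_*}U}\,\frac{dU}{2(U+V_*)}+O(e^{-cv_3}),\qquad V_*=\rho(u_*,v_3)\le2\int_{v_3}^\infty\lambda .
\]
As $v_3\to\infty$, $V_*\to0$. The measure in the integral then has mass tending to $\pi/2$ and concentrates near $U=0$, where $X=X_0$. So $\Psi_0\to X_0$.
\end{proof}

\section{Summary and conclusions}

We have derived the inner structure seen in \cite{OP} from the tail on the event horizon, for any non-zero coupling and any subextremal, non-zero final charge. The Cauchy horizon is a weak null singularity, no part of it is static, and the mass inflates along all of it with exponent $\kappa$.

At its end the Cauchy horizon meets a singularity at $r=0$. Although the tail decays, it leaves an oscillation of finite size on that singularity. The parameter that fixes the Kasner exponents runs around a circle of radius $R=[(r_+-r_-)/\pi|eQ_\infty|r_-]^{1/2}$, and it completes infinitely many turns before the junction is reached. Thus the degeneration to $(1,0,0)$ proved in \cite{V25a} for non-oscillating fields does not occur for the tails expected in charged collapse. The two results are compatible: $R$ diverges as $e\to0$, and large $|\Psi|$ in (\ref{kasner}) corresponds to $(1,0,0)$.

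Three matters are not settled here. We have assumed (H1) and (H2), and have not derived them from Cauchy data. In the exceptional case $|\Psi_0|=R$ we have not described the singularity near the zeros of $\Xi$. Finally, the analysis does not reach the center of the collapsing matter, so it says nothing about locally naked singularities there.

\begin{thebibliography}{99}
\bibitem{Penrose} R. Penrose, in \emph{Battelle Rencontres}, eds. C. DeWitt and J. A. Wheeler (Benjamin, 1968).
\bibitem{PI} E. Poisson and W. Israel, Phys. Rev. D \textbf{41}, 1796 (1990).
\bibitem{Ori} A. Ori, Phys. Rev. Lett. \textbf{67}, 789 (1991).
\bibitem{HPmass} S. Hod and T. Piran, Phys. Rev. Lett. \textbf{81}, 1554 (1998).
\bibitem{OP} Y. Oren and T. Piran, Phys. Rev. D \textbf{68}, 044013 (2003), arXiv:gr-qc/0306078.
\bibitem{HPtail} S. Hod and T. Piran, Phys. Rev. D \textbf{58}, 024017, 024018 and 024019 (1998).
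\bibitem{Gajic} D. Gajic, \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes II: late-time tails and instabilities}, arXiv:2603.28861.
\bibitem{Daf} M. Dafermos, Comm. Pure Appl. Math. \textbf{58}, 445 (2005).
\bibitem{LO} J. Luk and S.-J. Oh, Ann. of Math. \textbf{190}, 1 (2019).
\bibitem{LOS} J. Luk, S.-J. Oh and Y. Shlapentokh-Rothman, \emph{A scattering theory approach to Cauchy horizon instability and applications to mass inflation}, arXiv:2201.12294.
\bibitem{Gautam} O. Gautam, \emph{Late-time tails and mass inflation for the spherically symmetric Einstein--Maxwell--scalar field system}, preprint (2024).
\bibitem{V18} M. Van de Moortel, Commun. Math. Phys. \textbf{360}, 103 (2018).
\bibitem{V23} M. Van de Moortel, Duke Math. J. \textbf{172}, 2957 (2023).
\bibitem{V21} M. Van de Moortel, \emph{Mass inflation and the $C^2$-inextendibility of spherically symmetric charged scalar field dynamical black holes}, arXiv:2001.11156.
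\bibitem{KV} C. Kehle and M. Van de Moortel, Anal. PDE \textbf{17}, 1501 (2024).
\bibitem{V25a} M. Van de Moortel, \emph{The coexistence of null and spacelike singularities inside spherically symmetric black holes}, arXiv:2504.12370.
\bibitem{V25b} M. Van de Moortel, \emph{Asymptotically flat black holes with a singular Cauchy horizon and a spacelike singularity}, arXiv:2510.07431.
\bibitem{Kom} J. Kommemi, Commun. Math. Phys. \textbf{323}, 35 (2013).
\bibitem{Yur} U. Yurtsever, Phys. Rev. D \textbf{38}, 1706 (1988).
\bibitem{HE} I. Hauser and F. J. Ernst, J. Math. Phys. \textbf{30}, 872 (1989).
\bibitem{HHKS} S. A. Hartnoll, G. T. Horowitz, J. Kruthoff and J. E. Santos, SciPost Phys. \textbf{10}, 009 (2021).
\bibitem{LV} W. Li and M. Van de Moortel, \emph{Kasner bounces and fluctuating collapse inside hairy black holes with charged matter}, arXiv:2302.00046.
\bibitem{Li} W. Li, \emph{BKL bounces outside homogeneity: Einstein--Maxwell--scalar field in surface symmetry}, arXiv:2408.12434.
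\end{thebibliography}

\end{document}
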